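\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hs}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Vortex nucleation and Feynman's rule]
{Vortex nucleation and Feynman's rule for a Ginzburg-Landau type model of rotating Bose-Einstein condensates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dissipative Gross-Pitaevskii equation with rotation, in two and three dimensions, creates the number of vortices predicted by Feynman. Every solution converges to a stationary state, which is stable for generic initial data. In the units of the harmonic trap, and for large chemical potential $\mu$, every stable state carries $\Omega R^2+O(\mu^{-1/3}R^2)$ vortices, counted with sign. Here $\Omega$ is the angular velocity and $R$ is the radius of the cloud. Generic solutions therefore nucleate vortices once $\Omega\ge C\mu^{-1/3}$, and this order is optimal. For rapid rotation we also show that the vortices are uniformly distributed, from the lowest Landau level regime to the Thomas-Fermi regime. No assumption is made on the energy or on the vortex cores.
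\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical motivation}
The velocity of a superfluid is the gradient of a phase, so it cannot rotate rigidly. Feynman \cite{Fe} argued that it imitates a rigid rotation of angular velocity $\Omega$ by forming quantized vortices, $\Omega/\pi$ of them per unit area. In a stirred Bose-Einstein condensate these vortices enter through the edge of the cloud, and some damping is needed for them to settle. The standard model for this process \cite{TKU} is the \emph{dissipative Gross-Pitaevskii equation}
\begin{equation}\label{GP}
-e^{i\vartheta}\partial_t\psi=-\frac12\Delta\psi+\frac{\omega^2}2|x|^2\psi+\lambda|\psi|^2\psi-\Omega L\psi-\mu\psi,\qquad \psi(0)=\psi_0 .
\end{equation}
Here $x\in\R^d$ with $d\in\{2,3\}$, $L=-i(x_1\partial_2-x_2\partial_1)$, $\lambda>0$, $|\Omega|<\omega$ and $|\vartheta|<\frac\pi2$.

Simulations and formal asymptotics suggest the following picture for $\mu\gg\omega$. The vortex-free state survives until $\Omega/\omega$ is of order $(\mu/\omega)^{-1/3}$, when surface waves become unstable \cite{An,CGKT}. Beyond this speed vortices enter, and the solution relaxes to a state which obeys Feynman's rule. The weakly nonlinear analysis of \cite{TKKC} describes the beginning of the process but, as noted there, it does not predict how many vortices survive.

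Cheskidov, Marahrens and Sparber \cite{CMS} proved that \eqref{GP} is globally well-posed and has a finite-dimensional global attractor. They observed that their bound on the dimension diverges as $|\Omega|\to\omega$, in agreement with the creation of vortex lattices, and they left open what individual solutions do for large times. For a mass-preserving variant, Antonelli and Shakarov \cite{AS} obtained convergence to a stationary state along a sequence of times. Neither result says whether any vortex is ever formed. Our purpose is to show that vortices are formed, and to count them.

\subsection{Mathematical setting and main results}
After a scaling and a reflection we may assume
\[
\omega=\lambda=1,\qquad 0\le\Omega<1 .
\]
We also assume $\mu>\frac d2$; for $\mu<\frac d2$ all solutions tend to zero \cite{CMS}. We write $x=(x',x_3)$ and $x^\perp=(-x_2,x_1,0)$, with the convention that everything involving $x_3$ is omitted when $d=2$. Let
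\[
\Sigma=\{f\in H^1(\R^d):|x|f\in L^2(\R^d)\},\qquad H_\Omega=-\tfrac12\Delta+\tfrac12|x|^2-\Omega L .
\]
We regard $\Sigma$ and $L^2$ as real Hilbert spaces and write $(f,g)=\re\int\bar fg$ and $\|f\|=(f,f)^{1/2}$. The \emph{stationary states} of \eqref{GP} are the critical points $\varphi\in\Sigma$ of the free energy
\[
F(\psi)=(\psi,(H_\Omega-\mu)\psi)+\frac12\int|\psi|^4 .
\]
The second order term in the expansion of $F(\varphi+\zeta)$ is
\begin{equation}\label{Q}
Q(\zeta)=(\zeta,\Hs\zeta),\qquad \Hs\zeta=(H_\Omega-\mu+|\varphi|^2)\zeta+2\re(\bar\varphi\zeta)\varphi .
\end{equation}
Following \cite{Se}, we call $\varphi$ \emph{stable} if $Q(\zeta)\ge0$ for all $\zeta\in\Sigma$ with $(\zeta,\varphi)=0$. This class contains all local minimizers of $F$, and all local minimizers of the Gross-Pitaevskii energy at fixed mass.

The shape of the cloud is described by
\begin{equation}\label{n}
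n(x)=n_0-\frac{1-\Omega^2}2|x'|^2-\frac{x_3^2}2,\qquad n_0=\mu-\frac d2,\qquad R^2=\frac{2n_0}{1-\Omega^2},
\end{equation}
so that $R$ is the equatorial radius of $\{n>0\}$. The superfluid velocity is $v=\im(\nabla\varphi/\varphi)$. A \emph{horizontal circle} is a counterclockwise circle in a plane $x_3=\mathrm{const}$. If $\varphi$ has no zero on such a circle $\Gamma$, the winding number
\[
N(\varphi,\Gamma)=\frac1{2\pi}\oint_\Gamma v\cdot dl\in\Z
\]
counts, with sign, the vortices ($d=2$) or vortex lines ($d=3$) encircled by $\Gamma$. For a circle of radius $r$, Feynman's rule predicts $N\approx\Omega r^2$.

Finally, we call a subset of $\Sigma$ \emph{negligible} if it is contained in a meagre Borel set which is null for every Gaussian measure with full support on $\Sigma$.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, $0\le\Omega<1$, $\mu>\frac d2$ and $|\vartheta|<\frac\pi2$. For every $\psi_0\in\Sigma$, the solution of \eqref{GP} converges as $t\to\infty$, in $\Sigma$ and locally uniformly, to a stationary state $\varphi$. This state is stable for all $\psi_0$ outside a negligible set.

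Moreover, there are absolute constants $c,C>0$ such that the following holds for $\mu\ge30$.
\begin{itemize}
\item[(i)] For every stable state $\varphi$ there is a horizontal circle $\Gamma$, centered on the axis of rotation and of radius $r$ with $1-C\mu^{-2/3}\le r^2/R^2\le1$, on which $\varphi$ has no zero and
\begin{equation}\label{feynman}
\big|N(\varphi,\Gamma)-\Omega R^2\big|\le C\mu^{-1/3}R^2 .
\end{equation}
If $\psi(t)\to\varphi$, then $N(\psi(t),\Gamma)=N(\varphi,\Gamma)$ for all large $t$. If $d=2$, then $\Gamma$ encloses at least $c|N(\varphi,\Gamma)|$ distinct zeros of $\varphi$.
\item[(ii)] If $\Omega\le c\mu^{-1/3}$, there is a nonempty open set of initial data for which the limit $\varphi$ has no zeros.
\end{itemize}
\end{theorem}

Suppose, for instance, that $\Omega\in(0,1)$ is fixed and $\mu$ is large, and start from the condensate at rest plus an arbitrarily small nondegenerate Gaussian noise. Then, almost surely and however weak the damping is, the solution ends up with $\Omega R^2(1+O(\mu^{-1/3}))$ vortices. Some exceptional set is unavoidable, since radial data remain radial.

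Part (ii) shows that the exponent in \eqref{feynman} cannot be improved uniformly in $\Omega$. It also confirms the order of the threshold predicted in \cite{An,CGKT}. This threshold is much larger than the speed $\mu^{-1}\log\mu$ at which vortices first lower the energy (see \cite{IM} for $d=2$). The limit $\varphi$ therefore need not be a ground state, and \eqref{feynman} has to be proved for all stable states.

Our second result concerns the limit $\Omega\to1$ singled out in \cite{CMS}. It puts no restriction on $\mu>\frac d2$.

\begin{theorem}\label{uniform}
Let $R\ge1$, $0<\delta<1$ and $\varepsilon=\sqrt{1-\Omega^2}+R^{-1}$. There is a constant $C_\delta$, depending only on $\delta$, such that every stable state $\varphi$ has the following properties.
\begin{itemize}
\item[(i)] If $d=2$, the zeros $a$ of $\varphi$ are isolated. Their degrees $d_a$ satisfy
\[
\Big|\frac1{R^2}\sum_ad_a\,\chi\Big(\frac aR\Big)-\frac\Omega\pi\int\chi\Big|\le C_\delta\,\varepsilon\,\|\nabla\chi\|_{L^\infty}
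\]
for every $\chi\in C^1$ supported in $\{|y|^2\le1-\delta\}$.
\item[(ii)] Let $d\in\{2,3\}$, and let $\Gamma_0\subset\{n\ge\delta n_0\}$ be a horizontal circle, with any center, of radius at least $\mu^{-1/2}$. Within distance $\mu^{-1/2}$ of $\Gamma_0$ there is a horizontal circle $\Gamma$, of radius $r$, on which $\varphi$ has no zero and
\[
|N(\varphi,\Gamma)-\Omega r^2|\le C_\delta\,\varepsilon\,rR .
\]
\end{itemize}
\end{theorem}

Thus, whenever $\Omega\to1$ and $R\to\infty$, the vortices created by generic solutions fill the cloud with the density $\Omega/\pi$.

The earlier derivations of Feynman's rule from Gross-Pitaevskii theory that we know of concern global minimizers with small vortex cores, and rest on matching energy bounds \cite{CY,CPRY}. In the lowest Landau level regime, Nguyen and Rougerie \cite{NR} found the limiting matter density of ground states, and Di Fratta and Slastikov \cite{DS} identified its coefficient with that of the triangular lattice. In \cite{NR} it is described as a hard problem to obtain the vortex density from such results. Theorem \ref{uniform} applies to the Gross-Pitaevskii ground states of that regime and gives the leading term.

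Much less is known about critical points which do not minimize. For the related Ginzburg-Landau model of superconductivity there are conditions on limiting vorticities under a priori energy bounds \cite{SS,Ro}, and constructions of many different local minimizers \cite{CJ}. Stable solutions of the planar equation without magnetic field whose modulus tends to one at infinity were recently classified in \cite{St}. To our knowledge, Theorem \ref{main} is the first proof that the dynamics \eqref{GP} produces Feynman's number of vortices.

\begin{remark}
We do not prove that the vortices form a triangular lattice, and we do not exclude pairs of vortices of opposite sign. For fixed $\Omega<1$ we determine the total number of vortices, but their uniform distribution in the interior is obtained only as $\Omega\to1$.
\end{remark}

The proof uses no energy asymptotics. It rests on a form of Landau's criterion, Proposition \ref{landau}: in a stable state, the velocity relative to the rigid rotation is bounded in local mean by a constant times the speed of sound $\sqrt{1+n}$. The reason is that stability forbids the density to be small on a whole cell of the size of the healing length. On each cell, the rescaled solution is then a nondegenerate analytic function, whose phase cannot wind much. We apply this bound along the edge of the cloud, where the speed of sound is only of order $\mu^{1/6}$ while the rigid rotation has speed $\Omega R$.

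After some preliminaries in Section \ref{sec:prelim}, we treat the dynamics in Section \ref{sec:conv}. The density bounds are proved in Section \ref{sec:density}, and the vortices are counted in Section \ref{sec:count}. Section \ref{sec:free} deals with slow rotation. The estimate for analytic functions is proved in the appendix.

\section{Mathematical preliminaries}\label{sec:prelim}

\subsection{The semiflow}
The operator $H_\Omega\ge\frac d2$ is self-adjoint, with compact resolvent and form domain $\Sigma$. For every $\psi_0\in\Sigma$ there is a unique solution $\psi(t)=S_t\psi_0$ in $C([0,\infty);\Sigma)$, see \cite[Theorem 1.1]{CMS}.

Since $e^{-i\vartheta}H_\Omega$ is sectorial and $\psi\mapsto|\psi|^2\psi$ is a continuous real polynomial map from $\Sigma$ to $L^2$, the theory of \cite[Chapter 3]{He} gives the following facts. The maps $S_t$ are $C^1$ on $\Sigma$. For $t>0$, solutions are $C^1$ with values in $\Sigma$ and continuous with values in $D(H_\Omega)$. An orbit which is bounded in $\Sigma$ is, for $t\ge1$, precompact in $D(H_\Omega^s)$ for every $s<1$. For $s>\frac34$, convergence in this space implies convergence in $\Sigma$ and locally uniform convergence.

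With $\gamma=\cos\vartheta>0$ we have
\begin{equation}\label{lyap}
\frac d{dt}F(\psi(t))=-2\gamma\|\partial_t\psi\|^2 .
\end{equation}
Splitting $\|\psi\|^2$ into the integrals over a large ball and its complement shows that $\mu\|\psi\|^2\le\frac12(\psi,H_\Omega\psi)+\frac12\int|\psi|^4+C$. Hence $F$ is coercive and all orbits are bounded in $\Sigma$.

\subsection{Basic properties of stable states}
Stationary states are real analytic by elliptic regularity. In terms of $D=\nabla-i\Omega x^\perp$,
\begin{equation}\label{magnetic}
H_\Omega-\mu=-\tfrac12D^2-n(x)-\tfrac d2 .
\end{equation}

\begin{lemma}\label{test}
Let $\varphi$ be stable, $y\in\R^d$, and let $\chi\in\Sigma$ be real and even with $\|\chi\|=1$. Then
\[
3\int|\varphi(y+z)|^2\chi(z)^2\,dz\ge n(y)+\frac d2-(\chi,H_0\chi).
\]
In particular, $\varphi\not\equiv0$.
\end{lemma}

\begin{proof}
Let $\zeta(x)=e^{i\alpha}e^{i\Omega y^\perp\cdot x}\chi(x-y)$, with $\alpha\in\R$ chosen so that $(\zeta,\varphi)=0$. With $z=x-y$ we have $|D\zeta|^2=|\nabla\chi(z)|^2+\Omega^2|z'|^2\chi(z)^2$. Since $\chi$ is even, \eqref{magnetic} gives
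\[
(\zeta,(H_\Omega-\mu)\zeta)=(\chi,H_0\chi)-\tfrac d2-n(y).
\]
The inequality follows from $0\le Q(\zeta)\le(\zeta,(H_\Omega-\mu+3|\varphi|^2)\zeta)$. For $y=0$ and the Gaussian ground state $\chi$ of $H_0$, its right-hand side equals $n_0>0$.
\end{proof}

The next lemma is a variant of Courant's nodal domain argument.

\begin{lemma}\label{nodal}
The zero set $Z$ of a stable state has dimension at most $d-2$. In particular, $Z$ is discrete if $d=2$, and almost every horizontal circle around a given vertical axis avoids $Z$.
\end{lemma}

\begin{proof}
The set $Z$ is a proper real analytic subset of $\R^d$. Suppose that it has dimension $d-1$. By the theorem of Borel and Haefliger \cite{BH}, it carries a nonzero fundamental class in the Borel-Moore homology group $H_{d-1}(Z;\Z_2)$. By Alexander duality, $\R^d\setminus Z$ is disconnected.

Let $U$ be one of its components and put $\zeta=i\varphi\mathbf 1_U$. Then $\zeta\in\Sigma$, $\nabla\zeta=i\mathbf 1_U\nabla\varphi$ and $\re(\bar\varphi\zeta)=0$. Testing the equation for $\varphi$ with $\varphi\mathbf 1_U$ gives $Q(\zeta)=0$. Hence $\zeta$ minimizes $Q$ on the hyperplane orthogonal to $\varphi$, and so $\Hs\zeta=\kappa\varphi$ for some $\kappa\in\R$. Looking at another component, we find $\kappa=0$. Thus $\zeta$ solves a linear elliptic system with analytic coefficients, and is analytic. This is impossible, since $\zeta$ vanishes on an open set but not on $U$.

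For the last assertion, note that a circle around the given axis is determined by $d-1$ parameters, which are Lipschitz functions of any of its points.
\end{proof}

\subsection{The phase of a nondegenerate solution}
Let $I_K=[-K,K]$.

\begin{lemma}\label{phase}
Let $K,M\ge1$, and let $u$ be a smooth complex-valued solution of
\[
\Delta u=b\cdot\nabla u+cu+a|u|^2u\qquad\text{on }I_{K+1}^d,
\]
where $a$ is constant, $b$ is affine, $c$ is a quadratic polynomial, and all their coefficients have modulus at most $M$. Assume that $|u|\le M$ on $I_{K+1}^d$ and that $\max_{I_K^d}|u|\ge1/M$. Then
\[
\int_{I_K^d}\Big|\im\frac{\nabla u}u\Big|\le C(K,M),
\]
and $u$ vanishes at the origin to order at most $C(K,M)$.
\end{lemma}

The proof is given in the appendix. It follows the classical idea of controlling zeros by holomorphic extension, see \cite{DF}, and \cite{Ku} for the Ginzburg-Landau equation. Note that only the imaginary part of $\nabla u/u$ can be bounded in this way, since $u$ may be close to a function which vanishes on a hypersurface.

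\section{Convergence to stable states}\label{sec:conv}

This section proves the first part of Theorem \ref{main}. Constants here may depend on all parameters.

\begin{proposition}\label{conv}
Every solution of \eqref{GP} converges, in $\Sigma$ and locally uniformly, to a stationary state.
\end{proposition}

\begin{proof}
We use Simon's argument \cite{Si}. By precompactness and \eqref{lyap}, the orbit accumulates at a stationary state $\varphi$, and $e(t)=F(\psi(t))-F(\varphi)$ decreases to zero. We may assume $e(t)>0$, since otherwise $\psi$ is eventually constant.

The functional $F$ is analytic on $\Sigma$. Its Hessian at $\varphi$ is a compact perturbation of the isomorphism $2H_\Omega:\Sigma\to\Sigma^*$, hence Fredholm of index zero. Under these hypotheses the \L ojasiewicz-Simon inequality \cite[Theorem 1]{FM} provides $\theta\in[\frac12,1)$ such that
\[
\|F'(u)\|_{\Sigma^*}\ge c\,|F(u)-F(\varphi)|^\theta\qquad\text{for $u$ near $\varphi$ in $\Sigma$.}
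\]
On the compact closure of $\{\psi(t):t\ge1\}$, the topologies of $L^2$, $\Sigma$ and $D(H_\Omega^{7/8})$ coincide. Moreover, $\|F'(\psi)\|_{\Sigma^*}\le C\|\partial_t\psi\|$. Hence there is $\sigma>0$ such that, for $t\ge1$,
\[
-\frac d{dt}\,e(t)^{1-\theta}\ge c\,\|\partial_t\psi\|\qquad\text{whenever }\|\psi(t)-\varphi\|<\sigma .
\]
Start from a time at which $\|\psi(t)-\varphi\|$ and $e(t)$ are small. The inequality shows that the orbit never leaves this ball and has finite length in $L^2$. So it converges to $\varphi$ in $L^2$, and then in $D(H_\Omega^{7/8})$.
\end{proof}

Stationary states may be degenerate and are not isolated. We deal with this by a cone condition, in place of the usual stable manifold theorem \cite[Chapters 5 and 6]{He}.

\begin{lemma}\label{cone}
Let $\varphi$ be a stationary state for which $Q$ takes a negative value. There are $\kappa,\epsilon>0$ such that the form $G(w)=Q(w)+\kappa\|w\|^2$ takes a negative value and has the following property. If two solutions satisfy $\|\psi_j(t)-\varphi\|_\Sigma<\epsilon$ for all $t\ge T>0$, then $G(\psi_1(T)-\psi_2(T))\ge0$.
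\end{lemma}

\begin{proof}
The operator $\Hs$ is self-adjoint with compact resolvent. Let $-\nu$ be its negative eigenvalue closest to zero, so that $\nu Q(w)\ge-\|\Hs w\|^2$. Put $\kappa=\min\{1,\gamma^2\nu/4\}$. Since $\kappa<\nu$, the form $G$ takes a negative value.

The difference $w=\psi_1-\psi_2$ satisfies $\partial_tw=-e^{-i\vartheta}(\Hs w+g)$, where
\[
\|g\|\le C\epsilon\|w\|_\Sigma\le C\epsilon(\|\Hs w\|+\|w\|).
\]
For small $\epsilon$ we obtain
\begin{align*}
\frac d{dt}G(w)&\le-2\gamma\|\Hs w\|^2+2\kappa\|\Hs w\|\|w\|+C\epsilon\big(\|\Hs w\|^2+\|w\|^2\big)\\
&\le-\gamma\|\Hs w\|^2+\Big(\frac{2\kappa^2}\gamma+C\epsilon\Big)\|w\|^2\le\gamma\nu\,G(w).
\end{align*}
If $G(w(T))<0$, then $G(w(t))\to-\infty$. This contradicts the boundedness of $w$ in $\Sigma$.
\end{proof}

\begin{lemma}\label{dense}
For $T>0$ and $p\in\Sigma$, the derivative $S_T'(p)$ has dense range in $\Sigma$.
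\end{lemma}

\begin{proof}
The linearized equation is $\partial_tw=-e^{-i\vartheta}(H_\Omega+B(t))w$, where $B(t)$ is symmetric and uniformly bounded from $\Sigma$ to $L^2$. Let $\ell\in\Sigma^*$ annihilate the range, and solve the adjoint problem
\[
\partial_tz=-(H_\Omega+B(T-t))e^{i\vartheta}z,\qquad z(0)=\ell .
\]
Then $z\in C([0,T];\Sigma^*)$, and $z$ is a strong solution for $t>0$ by parabolic smoothing. As $(z(T-t),w(t))$ is constant, $z(T)=0$.

We now use the standard proof of backward uniqueness \cite{Gh}. On an interval where $z\ne0$, let $\Lambda=(z,H_\Omega z)/\|z\|^2\ge\frac d2$ and $Y=H_\Omega z-\Lambda z$. The complex inner product of $H_\Omega z$ and $Y$ equals $\|Y\|^2$, so
\[
\Lambda'=\frac{2(\partial_tz,Y)}{\|z\|^2}\le\frac{-2\gamma\|Y\|^2+C\|z\|_\Sigma\|Y\|}{\|z\|^2}\le C\Lambda,\qquad\frac d{dt}\log\|z\|\ge-C\Lambda .
\]
Hence $z$ cannot reach zero in finite time. It follows that $z=0$ on $(0,T]$, and so $\ell=0$.
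\end{proof}

\begin{proposition}\label{generic}
For $\psi_0$ outside a negligible set, the limit of $\psi(t)$ satisfies $Q\ge0$ on $\Sigma$.
\end{proposition}

\begin{proof}
By separability, the stationary states for which $Q\not\ge0$ are covered by countably many of the open balls of Lemma \ref{cone}. It therefore suffices to fix one such ball and an integer $T\ge1$, and to show that
\[
E=\{\psi_0:\|S_t\psi_0-\varphi\|_\Sigma<\epsilon\text{ for all }t\ge T\}
\]
is negligible. By separability again, it is enough to do so near a given point $p\in\Sigma$.

By Lemma \ref{dense}, the open cone
\[
\mathcal C=\{e\in\Sigma:G(S_T'(p)e)<-\eta\|e\|_\Sigma^2\}
\]
is nonempty for some $\eta>0$. Since $S_T$ is $C^1$, there is a ball $V$ around $p$ such that $G(S_Tp_1-S_Tp_2)<0$ whenever $p_1,p_2\in V$ and $p_1-p_2\in\mathcal C$. By Lemma \ref{cone}, no two points of $E\cap V$ differ by an element of $\mathcal C$. The same is true of the closure $E'$ of $E\cap V$, because $\mathcal C$ is open.

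Thus $E'$ meets each line with direction $e\in\mathcal C$ at most once, and is nowhere dense. A Gaussian measure with full support has a dense Cameron-Martin space \cite{Bo}, so we may choose $e$ in that space. The conditional measures on the lines parallel to $e$ are then nondegenerate Gaussians, and $E'$ is a null set.
\end{proof}

\section{Bounds on the density}\label{sec:density}

From now on $R\ge1$, and constants do not depend on $\mu$, $\Omega$ or $\varphi$. We shall show that $|\varphi|^2$ is locally of size $n$. For small $n_0$ the maximum principle does not give the upper bound, and we first treat this case. The result is a local analogue of an estimate of Fournais and Helffer \cite{FH} near the second critical field, with a different proof.

\begin{lemma}\label{low}
There are absolute constants $\epsilon\in(0,1]$ and $C$ such that, if $n_0\le\frac16$ and $|y'|\le R$, every stationary state satisfies
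\[
\int e^{-\epsilon|x'-y'|}|\varphi|^4\,dx\le Cn_0^2 .
\]
\end{lemma}

\begin{proof}
We have $1-\Omega\le1-\Omega^2=2n_0/R^2\le2n_0$, and in particular $\Omega\ge\frac12$. Put $z=x_1+ix_2$, $\D=2\partial_{\bar z}+\Omega z$ and $a=\partial_3+x_3$. The equation becomes
\begin{equation}\label{factor}
\tfrac12\D^*\D\varphi+\tfrac12a^*a\varphi+|\varphi|^2\varphi=p\varphi,\qquad p=n_0+1-\Omega-n_0\frac{|x'|^2}{R^2}.
\end{equation}
Note that $p\le\frac12$ and $|p|\le5n_0(1+|x'-y'|^2)$.

For $d=3$, write $\varphi=\varphi_\parallel(x')g(x_3)+\varphi_\perp$, where $g=\pi^{-1/4}e^{-x_3^2/2}$ and $\varphi_\perp$ is orthogonal to $g$ in $L^2(dx_3)$. Let $q(x')$ be the $L^4(dx_3)$ norm of $\varphi$. For $d=2$, put $\varphi_\parallel=\varphi$, $\varphi_\perp=0$ and $q=|\varphi|$. In both cases let $h=\D\varphi_\parallel$, and note that $|\varphi_\parallel|\le Cq$.

We test \eqref{factor} with $w\varphi$, where $w=e^{-\epsilon|x'-y'|}$. Since $a^*a\ge2$ on the orthogonal complement of $g$, the quadratic terms involving $\varphi_\perp$ contribute at least
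\[
\int w\Big(\tfrac12|\D\varphi_\perp|^2+(1-p)|\varphi_\perp|^2-\tfrac\epsilon2|\D\varphi_\perp||\varphi_\perp|\Big)\,dx\ge0 .
\]
Therefore, with integrals now taken over $\R^2$,
\begin{equation}\label{weighted}
\int wq^4\le C\int w|p|q^2+C\epsilon\int w|h|q .
\end{equation}

Projecting \eqref{factor} on $g$ gives $\frac12\D^*h=J$ with $|J|\le C(|p|q+q^3)$. Here $\D^*=-2\partial_z+\Omega\bar z$. For a fixed $z_0$, let
\[
E(z)=\exp\big(-\tfrac\Omega2|z|^2+\Omega z_0\bar z-\tfrac\Omega2|z_0|^2\big).
\]
Then $E(z_0)=1$, $|E|=e^{-\Omega|z-z_0|^2/2}$ and $\partial_z(Eh)=-EJ$. Since $h\in L^2$, the Cauchy-Pompeiu formula yields
\[
|h(z_0)|\le\frac1\pi\int\frac{e^{-|z-z_0|^2/4}}{|z-z_0|}\,|J(z)| .
\]
This kernel remains integrable after multiplication by $e^{|z-z_0|}$. The inequalities of H\"older and Young thus give, uniformly in $\epsilon\le1$,
\[
\int w|h|q\le C\Big(\int w|J|^{4/3}\Big)^{3/4}\Big(\int wq^4\Big)^{1/4}\le C\int w(p^2+q^4).
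\]
We insert this in \eqref{weighted} and fix $\epsilon$ small. The result is $\int wq^4\le C\int wp^2\le Cn_0^2$.
\end{proof}

For $0<\delta\le1$ we define the \emph{bulk} and the \emph{healing length} by
\[
\B_\delta=\big\{y:n(y)\ge\delta\min\{n_0,n_0^{1/3}\}\big\},\qquad\xi(y)=(1+n(y))^{-1/2}.
\]
Fix $y\in\B_\delta$, write $\xi=\xi(y)$, and rescale a stationary state by
\begin{equation}\label{u}
u(z)=n(y)^{-1/2}e^{-i\Omega y^\perp\cdot x}\varphi(x),\qquad x=y+\xi z,\quad z\in\R^d .
\end{equation}
By \eqref{magnetic},
\begin{equation}\label{rescaled}
-\tfrac12(\nabla-i\Omega\xi^2z^\perp)^2u+\beta|u|^2u=m(z)u,
\end{equation}
where $\beta=\xi^2n(y)\in(0,1)$ and $m(z)=\xi^2\big(n(y+\xi z)+\frac d2\big)$. Since $|\nabla n(y)|^2\le2n_0$, we have $\xi^3|\nabla n(y)|\le\sqrt2\,\delta^{-3/2}$. Hence all coefficients of \eqref{rescaled}, viewed as polynomials in $z$, are bounded in terms of $\delta$.

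\begin{proposition}\label{density}
Let $\varphi$ be stable and $y\in\B_\delta$. There is $K=K(\delta)\ge1$ such that
\[
\max_{|z|\le K}|u|^2\ge\frac16,\qquad\text{and}\qquad\max_{|z|\le\rho}|u|\le C(\delta,\rho)\quad\text{for every }\rho>0 .
\]
\end{proposition}

\begin{proof}
Equation \eqref{rescaled} implies
\begin{equation}\label{sub}
\tfrac14\Delta|u|^2\ge(\beta|u|^2-m)|u|^2 .
\end{equation}
We write $n=n(y)$ and distinguish two cases.

\emph{Case $n_0>\frac16$.} Here $n\ge\delta/6$, so $\beta\ge\delta/7$. For $|z_0|\le\rho$ and $A=A(\delta,\rho)$ large, $A(1-|z-z_0|^2)^{-2}$ is a supersolution of \eqref{sub} in the unit ball around $z_0$. By comparison, $|u(z_0)|^2\le A$.

By Lemma \ref{test}, the lower bound follows once we have a real, even, normalized $\chi$, supported in the ball of radius $K\xi$, with $(\chi,H_0\chi)\le\frac d2+\frac n2$. A fixed bump function, dilated to the radius $K_1n^{-1/2}$, satisfies
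\[
(\chi,H_0\chi)\le\frac{Cn}{K_1^2}+\frac{K_1^2}{2n}.
\]
This is at most $n/2$ if $K_1^2=4C$ and $n\ge n_1:=\max\{1,2K_1\}$, and then $n^{-1/2}\le\sqrt2\,\xi$. If $\delta/6\le n<n_1$, then $\xi$ is bounded below. In that case we truncate the Gaussian at a radius, depending on $\delta$, for which $(\chi,H_0\chi)\le\frac d2+\frac\delta{12}$.

\emph{Case $n_0\le\frac16$.} Here $n\ge\delta n_0$ and $\frac67\le\xi^2\le1$. Lemma \ref{low} bounds the $L^4$ norm of $u$ on $\{|z|\le\rho+1\}$ by $C(\delta,\rho)$. As $\Delta|u|^2\ge-C(\delta,\rho)|u|^2$ on this ball, the local maximum principle gives the upper bound.

For the lower bound, Lemma \ref{test} with the Gaussian $\chi$ gives $\int|\varphi(y+z)|^2\chi^2\ge n/3$. By Lemma \ref{low}, the region $|z|>K_2$ contributes at most
\[
Cn_0\Big(\int_{|z|>K_2}e^{\epsilon|z|}\chi^4\Big)^{1/2}\le\frac{\delta n_0}6\le\frac n6,
\]
if $K_2=K_2(\delta)$ is large. Hence $|\varphi|^2\ge n/6$ somewhere within distance $K_2$ of $y$.
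\end{proof}

\section{The vortices and their number}\label{sec:count}

\subsection{A Landau criterion for stable states}

\begin{proposition}\label{landau}
Let $R\ge1$, let $\varphi$ be stable and $y\in\B_\delta$. Then
\begin{equation}\label{landauineq}
\frac1{\xi(y)^d}\int_{|x-y|<\xi(y)}|v(x)-\Omega x^\perp|\,dx\le C_\delta\sqrt{1+n(y)} .
\end{equation}
If $d=2$ and $\varphi(y)=0$, then $|d_y|\le C_\delta$.
\end{proposition}

\begin{proof}
By Proposition \ref{density}, the function $u$ of \eqref{u} satisfies the hypotheses of Lemma \ref{phase}, with $K$ and $M$ depending only on $\delta$. The estimate \eqref{landauineq} follows, because
\[
v(x)-\Omega x^\perp=\frac1\xi\Big(\im\frac{\nabla u}u(z)-\Omega\xi^2z^\perp\Big).
\]

Let $d=2$. By Lemma \ref{phase}, $u$ vanishes at the origin to some order $k\le C_\delta$. After multiplying $u$ by a constant phase, we may assume that $\re u$ also vanishes to order exactly $k$. As $r\to0$, the function $\theta\mapsto r^{-k}\re u(r\cos\theta,r\sin\theta)$ converges, uniformly in a complex strip, to a nonzero trigonometric polynomial of degree at most $k$. By Hurwitz's theorem it has at most $2k$ real zeros per period when $r$ is small. A loop of winding number $d_y$ meets the imaginary axis at least $2|d_y|$ times. Hence $|d_y|\le k$.
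\end{proof}

\begin{lemma}\label{circles}
Let $R\ge1$ and let $\varphi$ be stable. Let $\Gamma_0\subset\B_\delta$ be a horizontal circle of radius $r_0\ge\eta$, and assume $\eta\le\xi\le\Lambda\eta$ on $\Gamma_0$. Consider the horizontal circles $\Gamma$ with the same axis as $\Gamma_0$, with radius $r\in(r_0-\frac\eta2,r_0)$, and with height within $\frac\eta2$ of that of $\Gamma_0$. For a set of positive measure of these circles, $\varphi$ has no zero on $\Gamma$ and
\[
|N(\varphi,\Gamma)-\Omega r^2|\le C(\delta,\Lambda)\,\frac{r_0}\eta .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{nodal}, almost all of these circles avoid the zeros of $\varphi$. For each of those,
\[
2\pi\big(N(\varphi,\Gamma)-\Omega r^2\big)=\oint_\Gamma(v-\Omega x^\perp)\cdot dl .
\]
The union of the circles is covered by at most $Cr_0/\eta$ balls of radius $\eta$ centered on $\Gamma_0$. By \eqref{landauineq}, the integral of $|v-\Omega x^\perp|$ over this union is at most $C(\delta,\Lambda)r_0\eta^{d-2}$. The set of parameters (radius and height) has measure $\eta^{d-1}/2$. The claim follows from Fubini's theorem.
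\end{proof}

\subsection{Proof of Feynman's rule}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(i)}]
Let $\mu\ge30$, so that $R\ge\sqrt{2n_0}\ge\sqrt\mu$. Let $\Gamma_0$ be the circle in the plane $x_3=0$ on which $n=n_0^{1/3}$. It lies in $\B_1$, its radius satisfies $r_0^2=R^2(1-n_0^{-2/3})$, and on it
\[
\xi=\eta:=(1+n_0^{1/3})^{-1/2},
\]
which is comparable to $\mu^{-1/6}$. Lemma \ref{circles} provides a circle $\Gamma$ with
\[
|N(\varphi,\Gamma)-\Omega r^2|\le CR\mu^{1/6}\le C\mu^{-1/3}R^2 .
\]
Its radius satisfies
\[
0\le R^2-r^2\le n_0^{-2/3}R^2+R\eta\le C\mu^{-2/3}R^2 .
\]
This proves \eqref{feynman}. If $\psi(t)\to\varphi$, the convergence is uniform on $\Gamma$ by Proposition \ref{conv}, so the winding numbers agree for large $t$.

If $d=2$, the disc bounded by $\Gamma$ lies in $\B_1$, and $N(\varphi,\Gamma)$ is the sum of the degrees of the zeros in it. These degrees are bounded by an absolute constant, by Proposition \ref{landau}. This gives the lower bound on the number of zeros.
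\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
The set $W=\{n\ge\delta n_0\}$ is contained in $\B_\delta$. On $W$ we have $\mu^{-1/2}\le\xi\le C_\delta\mu^{-1/2}$. Moreover,
\[
\sqrt\mu\le\sqrt{n_0}+\sqrt{d/2}\le C\varepsilon R .
\]
Part (ii) is therefore Lemma \ref{circles} with $\eta=\mu^{-1/2}$.

Let $d=2$. The zeros are isolated by Lemma \ref{nodal}. The disc $W=\{|x|^2\le(1-\delta)R^2\}$ is covered by at most $C\mu R^2$ discs of radius $\mu^{-1/2}$ with centers in $W$. Hence \eqref{landauineq} gives
\[
\int_W|v-\Omega x^\perp|\le C_\delta\sqrt\mu\,R^2\le C_\delta\,\varepsilon R^3 .
\]
For every $C^1$ function $\phi$ supported in $W$,
\[
2\pi\sum_ad_a\phi(a)-2\Omega\int\phi=\int(v-\Omega x^\perp)\cdot(\partial_2\phi,-\partial_1\phi).
\]
Indeed, this is Stokes' theorem if $\phi$ is constant near each zero. The general case follows by approximation with uniformly bounded gradients, since $v$ is integrable near $W$. Taking $\phi=\chi(\cdot/R)$ proves (i).
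\end{proof}

\begin{remark}
Let $d=2$, fix $\mu\in(1,3)$ and let $\Omega\to1$. The eigenvalues of $H_\Omega$ below $\mu$ are then of the form $1+j(1-\Omega)$ with $j=0,1,\dots$, and their number is asymptotic to $R^2$. In this regime, therefore, the number of vortices is asymptotically equal to the number of exponentially growing linear modes discussed in \cite{CMS}.
\end{remark}

\section{Asymptotically vortex-free solutions}\label{sec:free}

It remains to show that the threshold in Theorem \ref{main} has the right order.

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(ii)}]
For $\Omega=0$, the functional $F$ has a positive radial minimizer $f$, by the direct method and symmetrization. Since $Lf=0$, it is a stationary state for every $\Omega$. In this proof, $n=n_0-\frac12|x|^2$ and $\xi$ refer to $\Omega=0$. We put $n_*=n_0^{1/3}$ and note that $n_*\ge d$.

We first bound $f$ from below. Apply Proposition \ref{density} with $\Omega=0$ and $\delta=1$ at a point $y$ with $n(y)\ge n_*$. The rescaled function is positive and solves a linear equation with locally bounded coefficients. Harnack's inequality gives $f^2\ge c_1n(y)$ within distance $3\xi(y)$ of $y$, with an absolute constant $c_1\in(0,1]$. The shell $\{|n|\le n_*\}$ has thickness at most $2n_0^{-1/6}\le3(1+n_*)^{-1/2}$. Consequently,
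\begin{equation}\label{fbelow}
f^2\ge c_1\max\{n,n_*\}\qquad\text{on }\{n\ge-n_*\}.
\end{equation}

Let $A_-=H_0-\mu+f^2$ and $A_+=A_-+2f^2$, and let $\theta$ be the polar angle of $x'$. For $\zeta=a+ib$ with real $a$ and $b$, the form \eqref{Q} at $f$ is
\[
Q(\zeta)=(a,A_+a)+(b,A_-b)-2\Omega\int a\,\partial_\theta b .
\]
Since $A_-f=0$ and $f$ is positive and radial,
\[
(b,A_-b)=\frac12\int f^2\Big|\nabla\frac bf\Big|^2\ge\frac12\int\frac{(\partial_\theta b)^2}{|x'|^2}.
\]
In particular $A_-\ge0$, and its kernel is spanned by $f$. Using also $A_-\ge-n-\frac d2$ and \eqref{fbelow}, we find
\[
A_+\ge c_1A_-+2f^2\ge2f^2-c_1\Big(n+\frac d2\Big)\ge\frac{c_1}2\max\{n_*,-n\}\ge\frac{c_1}8\,n_0^{-2/3}|x|^2 .
\]
Finally,
\[
2\Omega|a\,\partial_\theta b|\le\frac{(\partial_\theta b)^2}{4|x'|^2}+4\Omega^2|x'|^2a^2 .
\]
If $\Omega\le\frac18\sqrt{c_1}\,\mu^{-1/3}$, these inequalities give
\[
Q(\zeta)\ge\tfrac12(a,A_+a)+\tfrac12(b,A_-b).
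\]

The operators $A_\pm$ have compact resolvent. Hence $Q(\zeta)\ge c'\|\zeta\|_\Sigma^2$ whenever $(\zeta,if)=0$, where $c'>0$ may depend on the parameters. Every $\psi$ near the circle $\mathcal O=\{e^{i\alpha}f:\alpha\in\R\}$ can be written as $e^{i\alpha}(f+\zeta)$, with $(\zeta,if)=0$ and $\|\zeta\|_\Sigma$ comparable to the distance from $\psi$ to $\mathcal O$. For small $\zeta$, both $F(f+\zeta)-F(f)$ and $F'(f+\zeta)\zeta$ are at least $\frac{c'}2\|\zeta\|_\Sigma^2$.

The first bound and \eqref{lyap} show that solutions starting close to $\mathcal O$ stay close to it. The second shows that there is no other stationary state nearby. By Proposition \ref{conv}, these solutions converge to points of $\mathcal O$, which have no zeros.
\end{proof}

\appendix
\section{Proof of Lemma \ref{phase}}

All constants depend only on $K$ and $M$.

\emph{Step 1: uniform analyticity.} Let $B$ be a unit ball centered at a point of $I_K^d$, let $\rho(z)$ be the distance from $z$ to $\partial B$, and put
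\[
M_k=\frac1{k!}\max_{|\alpha|=k}\sup_B\rho^k|\partial^\alpha u|,\qquad M_{-1}=M_{-2}=0 .
\]
We apply the interior estimate
\[
|\nabla w(z)|\le C\Big(r^{-1}\sup_{B_r(z)}|w|+r\sup_{B_r(z)}|\Delta w|\Big)
\]
to $w=\partial^\alpha u$ with $|\alpha|=k$ and $r=\kappa\rho(z)/(k+1)$, where $\kappa\le\frac12$. On $B_r(z)$ we have $\rho^j\ge\frac12\rho(z)^j$ for $j\le k+1$. The equation and Leibniz' rule therefore give
\[
M_{k+1}\le\frac C\kappa M_k+C\kappa\sum_{j=k-2}^{k+1}M_j+\frac{C\kappa}{(k+1)^2}\sum_{i+j+l=k}M_iM_jM_l .
\]
We fix $\kappa$ small enough to absorb the term $M_{k+1}$. The last sum has at most $(k+1)^2$ terms, so induction yields $M_k\le MA^k$ for a constant $A\ge1$. Thus
\begin{equation}\label{cauchy}
|\partial^\alpha u|\le MA^{|\alpha|}|\alpha|!\qquad\text{on }I_K^d .
\end{equation}
In particular, the restriction of $u/(2M)$ to any coordinate segment of $I_K^d$ extends to a holomorphic function $U$, with $|U|\le1$, on
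\[
\mathcal U=\{s\in\mathbb C:\operatorname{dist}(s,I_K)<1/(2A)\}.
\]

\emph{Step 2: one variable.} We claim that, for every such $U$ and every $s_0\in I_K$,
\begin{equation}\label{oned}
\int_{I_K}\Big(\log\frac1{|U|}+\Big|\im\frac{U'}U\Big|\Big)\,ds\le C\ell_0,\qquad\ell_0=\log\frac1{|U(s_0)|}.
\end{equation}
We may assume $\ell_0<\infty$. Let $\mathcal U'$ be the closed neighborhood of $I_K$ of width $1/(4A)$, and let $s_1,\dots,s_J$ be the zeros of $U$ in $\mathcal U'$, with multiplicity. Let $g$ be the Green function of $\mathcal U$, normalized so that $g(s,s_j)+\log|s-s_j|$ is harmonic. The function
\[
h=\log\frac1{|U|}-\sum_{j=1}^Jg(\cdot,s_j)
\]
is superharmonic in $\mathcal U$, nonnegative by the minimum principle, and harmonic in the interior of $\mathcal U'$. Since $g(s_0,s_j)\ge c$, evaluation at $s_0$ gives $J\le C\ell_0$ and $h(s_0)\le\ell_0$. By Harnack's inequality, $h+|\nabla h|\le C\ell_0$ on $I_K$.

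The functions $g(\cdot,s_j)+\log|\cdot-s_j|$ are uniformly bounded on $I_K$, together with their gradients. This proves the bound on the first term of \eqref{oned}. By the Cauchy-Riemann equations, $\im(U'/U)$ is the derivative of $\log(1/|U|)$ in the imaginary direction. Hence, almost everywhere on $I_K$,
\[
\Big|\im\frac{U'}U(s)\Big|\le C\ell_0+\sum_{j=1}^J\frac{|\im s_j|}{|s-s_j|^2}.
\]
Each term of the sum has integral at most $\pi$ over $\R$, and \eqref{oned} follows.

\emph{Step 3: conclusion.} Let $\ell=\log(2M/|u|)\ge0$. By \eqref{oned}, the integral of $\ell+|\im(\partial_ju/u)|$ over the $j$-th coordinate segment through any point $z\in I_K^d$ is at most $C\ell(z)$. By hypothesis, $\ell\le\log(2M^2)$ at some point of $I_K^d$. Starting from this point and integrating in the $d$ directions in turn, we obtain $\int_{I_K^d}\ell\le C$. Integrating the bound on segments once more over $z\in I_K^d$ gives
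\[
\int_{I_K^d}\Big|\im\frac{\partial_ju}u\Big|\le C\int_{I_K^d}\ell\le C .
\]
Finally, if $u$ vanishes to order $k$ at the origin, then \eqref{cauchy} and Taylor's formula give $|u(z)|\le2M\,2^{-k}$ for $\sum_j|z_j|\le1/(2A)$. Thus $\ell\ge k\log2$ on this set, and $k\le C$. \qed

\end{document}
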